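\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sign}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\title{Global existence for nonlinear wave equations\\ with hysteresis and nonconvex elastic laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the system of one-dimensional elastoplasticity
\[
\partial_t\big(g(u)+h(w)\big)-\partial_x v=0,\qquad \partial_t v-\partial_x u=0,
\]
where $w$ is obtained from $u$ through the Play hysteresis operator. The elastic law $g$ is increasing, analytic in a strip and asymptotically linear, and it may have any number of inflection points. We prove that a global entropy weak solution exists for all initial data of finite energy. The hysteresis relationship is imposed as a constraint together with an energy inequality, whose dissipation also confines the oscillations of approximate solutions. These oscillations are then excluded by a new reduction theorem for Young measures, based on the scattering theory of the entropy equation. Under one further condition on $g$ at infinity, the result also covers the purely elastic system $h=0$, for which the large data theory allowed at most one change of convexity. Finally, we prove stability with respect to Lipschitz solutions.
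\end{abstract}

\section{Introduction}

The subject of this paper is the following Cauchy problem for a quasilinear wave equation with hysteresis:
\begin{equation}\label{eq:P}
\begin{cases}
\partial_t\big(g(u)+h(w)\big)-\partial_x v=0 & \text{in } \R\times[0,+\infty[,\\
\partial_t v-\partial_x u=0 & \text{in } \R\times[0,+\infty[,\\
w=\F(u,w_0) & \text{in } \R\times[0,+\infty[,\\
(u,v,w)(x,0)=(u_0,v_0,w_0)(x) & \text{in } \R,
\end{cases}
\end{equation}
where $\F$ is the Play operator of amplitude $a>0$, and $u_0,v_0,w_0\in L^2(\R)$ satisfy $|u_0-w_0|\le a$. The system describes a bar with kinematic hardening: $u$ is the stress, $v$ the velocity, $w$ the back stress, and
\[
e=g(u),\qquad p=h(w)
\]
are the elastic and the plastic strain. Throughout the paper we assume:
\begin{itemize}
\item[(G)] $g:\R\to\R$ is not affine, $g(0)=0$ and $g'\ge\mu>0$. Moreover, $g$ extends holomorphically to a strip around the real axis, in which $|g''(u)|\le C(1+|u|)^{-1-\delta}$ for some $C,\delta>0$.
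\end{itemize}
In particular, $g'$ is bounded and has limits at $\pm\infty$. Nothing is required on the sign of $g''$. We treat two cases, the hysteretic one and the elastic one:
\begin{itemize}
\item[(H)] $h\in C^2(\R)$, $h(0)=0$, $\mu\le h'\le 1/\mu$ and $h''$ is bounded;
\item[(E)] $h=0$, and either $g'(+\infty)\neq g'(-\infty)$, or $g''$ decays exponentially on the real axis.
\end{itemize}
In case (E) the variable $w$ is to be ignored everywhere.

The Play operator acts at each point $x$ separately. Its output stays within distance $a$ of the input, and moves only when the input drags it. For an absolutely continuous input this means (see \cite[Chapter III]{V94})
\begin{equation}\label{eq:play}
|u-w|\le a,\qquad (u-w)\,\partial_t w=a\,|\partial_t w|.
\end{equation}
Regular solutions therefore satisfy $\partial_t\E-\partial_x(uv)+a|\partial_t h(w)|=0$, where
\[
\E=\frac12v^2+\int_0^u\xi g'(\xi)\,d\xi+\int_0^w\xi h'(\xi)\,d\xi
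\]
is the energy. It is a uniformly convex function of $(e,v,p)$ with gradient $(u,v,w)$, and we write $\E_0$ for its value at the initial data.

Since $g$ is nonlinear, shocks must be expected, and then the product in \eqref{eq:play} loses its meaning. For the scalar equation $\partial_t(u+w)+\partial_xf(u)=0$, Goatin and Moreti \cite{GM}, following Visintin, replace that product by an energy inequality containing the total variation of $\partial_tw$. This formulation survives the limit of approximate solutions, and it is our starting point.

\begin{defi}\label{def:sol}
A triple $u,v,w\in L^\infty(0,+\infty;L^2(\R))$ is an entropy weak solution to \eqref{eq:P} if:
\begin{enumerate}[i)]
\item for every $\phi\in C^1_c(\R\times[0,+\infty[)$,
\begin{align*}
&\iint\big[(g(u)+h(w))\partial_t\phi-v\,\partial_x\phi\big]+\int(g(u_0)+h(w_0))\phi(\cdot,0)=0,\\
&\iint\big[v\,\partial_t\phi-u\,\partial_x\phi\big]+\int v_0\,\phi(\cdot,0)=0;
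\end{align*}
\item $|u-w|\le a$ almost everywhere;
\item with $w$ extended by $w_0$ for $t<0$, $\partial_th(w)$ is a finite measure, and
\begin{equation}\label{eq:weakhys}
\iint\big[\E\,\partial_t\phi-uv\,\partial_x\phi\big]+\int\E_0\,\phi(\cdot,0)\ge a\int\phi\;d|\partial_th(w)|
\end{equation}
for every nonnegative $\phi\in C^1_c(\R\times[0,+\infty[)$ with $\partial_t\phi\le0$.
\end{enumerate}
\end{defi}

Condition iii) is a version of the weak hysteresis relationship of \cite{GM} that is local in space. If the solution is Lipschitz continuous on a rectangle $I\times[0,T]$ and attains the initial data, then \eqref{eq:weakhys} says that $\iint\phi\,[(u-w)\partial_tp-a|\partial_tp|]\ge0$ for the admissible $\phi$ supported there. By ii) the bracket is nonpositive, so it vanishes and \eqref{eq:play} holds.

Riemann problems and wave interactions in elastoplastic bars are studied in \cite{MC,AS,TP}. The Cauchy problem is well understood for linear elasticity, see e.g.\ \cite{NR,BaM}. For second order equations with hysteresis, Krej\v{c}\'\i\ \cite{K} obtains global regular solutions when the hysteresis loops are convex; for \eqref{eq:P} this forces $g$ to be affine. Visintin \cite{V02} constructs weak solutions for a large class of operators, again with a linear reversible part. The constructive results of \cite{BM1,BM2,GM} concern scalar equations. To our knowledge, no existence theorem for large data covers hysteresis together with nonlinear elasticity.

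Even for $h=0$ the large data theory is incomplete. Small $BV$ data can be handled for any smooth law \cite{BB}; see also \cite{Pa} for a recent front tracking approach. For large data, DiPerna \cite{DP} used compensated compactness \cite{Mu,Ta} to treat laws with one inflection point. His result was extended to unbounded solutions by Lin \cite{Li} and Shearer \cite{Sh}, and to more degenerate laws in \cite{Gr,CLL}; a kinetic proof is given in \cite{PT}. In all these works the law changes convexity at most once, and we know of no existence result for large data when it does so several times.

We prove that \eqref{eq:P} has a global entropy weak solution for all data of finite energy, in both cases (H) and (E); see Theorem \ref{teo:main}. The dissipation in \eqref{eq:weakhys} is used in two ways. First, it makes the plastic term a bounded measure, so that the div--curl lemma applies; relaxation and constraint terms are treated similarly in \cite{Tz,BBo}. Second, by an argument close to \cite{V02}, it confines the oscillations of the stress to an interval of length $4a$. This is why no extra condition at infinity is needed in case (H).

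The main new tool is Proposition \ref{prop:reduction}, which solves Tartar's equation without any convexity. It starts from entropies supported in half-planes, introduced by Serre \cite{Se} and used in \cite{Sh}. We realise them through the Jost solutions of a Zakharov--Shabat system \cite{ZS}. Analyticity of $g$ makes the reflection coefficient of this system exponentially small at high frequency, and unique continuation then takes the place of genuine nonlinearity.

The analyticity in (G) is essential to our proof. Also, we do not claim that $w=\F(u,w_0)$ holds pointwise once shocks have formed, nor that the solution is unique from then on.

The paper is organised as follows. Section 2 is devoted to Tartar's equation. In Section 3 we introduce a viscous approximation, prove its compactness and pass to the limit in the hysteresis relationship; the existence theorem and some examples close the section. Section 4 contains the stability estimate, and the Appendix an integrability lemma needed in case (E).

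\section{The Tartar equation}

\subsection{Entropy pairs}

We denote the elastic wave speed and the Riemann invariants by
\[
c=g'(u)^{-1/2},\qquad r=v+y,\qquad s=v-y,\qquad\text{where } y=\int_0^u\sqrt{g'(\xi)}\,d\xi .
\]
The speed $c$ lies between two positive constants, and $dy=c\,de$. Thus $u$, $e$ and $y$ are bi-Lipschitz functions of each other.

An entropy pair of the elastic system is a couple $P=(\eta,q)$ of complex valued functions of $(e,v)$ such that
\begin{equation}\label{eq:pair}
q_e=-c^2\eta_v,\qquad q_v=-\eta_e .
\end{equation}
In terms of $A=c^{1/2}\eta-c^{-1/2}q$ and $B=c^{1/2}\eta+c^{-1/2}q$, this reads
\begin{equation}\label{eq:AB}
A_y-A_v=\gamma B,\qquad B_y+B_v=\gamma A,\qquad
\gamma(y):=\frac{d}{dy}\log c^{1/2}=-\frac{g''(u)}{4g'(u)^{3/2}} .
\end{equation}

\begin{lem}\label{lem:gamma}
For some $\rho>0$, $\gamma$ extends holomorphically to $\{|\im y|<2\rho\}$, where $|\gamma(y)|\le C(1+|y|)^{-1-\delta}$.
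\end{lem}
\begin{proof}
Since $g''$ is bounded in the strip of (G), on a thinner strip $g'$ is bounded and $\operatorname{Re}g'\ge\mu/2$. There $\operatorname{Re}\sqrt{g'}\ge\sqrt{\mu/2}$, so $u\mapsto y$ is holomorphic and bi-Lipschitz, and its image contains a strip around $\R$. The claim follows from the formula for $\gamma$.
\end{proof}

We call \emph{mode of frequency $k$} an entropy pair with $(A,B)=e^{ikv}\psi(y)$. By \eqref{eq:AB}, $\psi=(\psi_1,\psi_2)$ is any solution of
\begin{equation}\label{eq:ZS}
\psi_1'=ik\psi_1+\gamma\psi_2,\qquad \psi_2'=-ik\psi_2+\gamma\psi_1 .
\end{equation}
For real $k$ we have $\big|(|\psi|^2)'\big|\le2|\gamma||\psi|^2$, hence
\begin{equation}\label{eq:bound}
|\psi(y)|\le e^{\|\gamma\|_{L^1}}|\psi(y')|\qquad\text{for all } y,y'\in\R .
\end{equation}
So modes of real frequency are bounded. By \eqref{eq:pair}, so are $\nabla q$, $\nabla\eta$ and $\nabla^2\eta$. The modes of frequency $0$ are the constant pairs.

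\subsection{The reflection coefficient}

Let $H_\pm$ be the algebra of the functions on $\R$ that extend to bounded continuous functions on $\{\pm\im k\ge0\}$, holomorphic in the interior. For $m$ bounded and continuous on $\R$, and $F\in C_c^\infty(\R)$, we set
\[
\langle m,F\rangle=\int_\R m(k)\hat F(k)\,dk,\qquad \hat F(k)=\frac1{2\pi}\int_\R F(\xi)e^{-ik\xi}\,d\xi .
\]
We denote by $\spec(m)$ the support of this distribution, which is empty only if $m=0$. We recall the classical Paley--Wiener characterisation of the Hardy classes (see e.g.\ \cite{Ko}):
\begin{equation}\label{eq:PW}
\begin{aligned}
\spec(m)\subset\,]-\infty,\xi]&\iff e^{-ik\xi}m\in H_-,\\
\spec(m)\subset[\xi,+\infty[&\iff e^{-ik\xi}m\in H_+ .
\end{aligned}
\end{equation}

For real $k$, the four Jost solutions of \eqref{eq:ZS} are defined by
\begin{align*}
\psi_E&\sim(e^{iky},0), & \psi_S&\sim(0,e^{-iky}) &&\text{as } y\to-\infty,\\
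\psi_W&\sim(e^{iky},0), & \psi_N&\sim(0,e^{-iky}) &&\text{as } y\to+\infty .
\end{align*}
Since $\psi_W,\psi_N$ form a basis, we can write
\begin{equation}\label{eq:scatt}
\psi_E=\alpha(k)\,\psi_W+\beta(k)\,\psi_N .
\end{equation}
The following facts belong to standard scattering theory, and we prove them for completeness.

\begin{lem}\label{lem:scatt}
The following hold.
\begin{enumerate}[i)]
\item For each $y$, the components of $e^{-iky}\psi_E$ and $e^{iky}\psi_N$ belong to $H_-$, and those of $e^{-iky}\psi_W$ and $e^{iky}\psi_S$ belong to $H_+$. The bounds are uniform in $y$.
\item $\alpha,1/\alpha\in H_-$, $\det(\psi_E,\psi_N)=\alpha(k)$ and $\det(\psi_W,\psi_S)=\alpha(-k)$.
\item $\beta$ is continuous, $\beta(-k)$ is the conjugate of $\beta(k)$, and $|\beta(k)|\le Ce^{-2\rho|k|}$.
\item $\beta$ is not identically zero.
\item In case {\rm (E)}, $\beta$ does not vanish identically on any neighbourhood of $0$.
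\end{enumerate}
\end{lem}
\begin{proof}
The function $\chi=e^{-iky}\psi_E$ is the solution of
\[
\chi_1(y)=1+\int_{-\infty}^y\gamma\chi_2\,dy',\qquad
\chi_2(y)=\int_{-\infty}^ye^{-2ik(y-y')}\gamma(y')\chi_1(y')\,dy' .
\]
The Neumann series converges uniformly for $y\in\R$ and $\im k\le0$, which proves i) for $\psi_E$. Let $J$ exchange the two components. Then $J\psi_N(-y)$ is the solution $\psi_E$ associated with $-\gamma(-y)$. Moreover, $\psi_S(\cdot,k)=J\psi_E(\cdot,-k)$ and $\psi_W(\cdot,k)=J\psi_N(\cdot,-k)$. This gives the rest of i).

Wronskians of \eqref{eq:ZS} are constant, so the determinants in ii) follow from \eqref{eq:scatt} and these symmetries. We have $\alpha=\chi_1(+\infty)\in H_-$. Integrating $(|\chi_1|^2-|\chi_2|^2)'=-4(\im k)|\chi_2|^2$, we get
\begin{equation}\label{eq:alpha}
|\alpha|^2=1+\lim_{y\to+\infty}|\chi_2|^2+4|\im k|\int_\R|\chi_2|^2\,dy\qquad(\im k\le0).
\end{equation}
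Hence $|\alpha|\ge1$, which proves ii). On the real axis, \eqref{eq:alpha} reads $|\alpha|^2=1+|\beta|^2$.

Expanding $\beta=\int e^{2iky}\gamma\chi_1\,dy$, we obtain
\begin{equation}\label{eq:beta}
\beta(k)=\sum_{n\text{ odd}}\ \int_{y_1>\dots>y_n}e^{2ik(y_1-y_2+\dots+y_n)}\prod_{j=1}^n\gamma(y_j)\,dy_1\cdots dy_n .
\end{equation}
This gives continuity and symmetry. Replace every $y_j$ by $y_j+z$ in the integrand. By Lemma \ref{lem:gamma} the result is holomorphic in $|\im z|<2\rho$. It is constant for real $z$, hence for all $z$. The choice $z=i\rho\sgn k$ proves iii).

If $\beta\equiv0$, then $|\alpha|=1$ on $\R$, so $|\alpha|\le1$ in the lower half-plane by the maximum principle for bounded functions. Then \eqref{eq:alpha} at $k=-i$ gives $\chi_2\equiv0$, whence $\chi_1\equiv1$ and $\gamma\equiv0$. This is excluded because $g$ is not affine, and iv) follows.

Finally, $\beta(0)=\sinh\int\gamma=\sinh\big(\frac14\log\frac{g'(-\infty)}{g'(+\infty)}\big)$, which settles the first alternative in (E). In the second one $\gamma$ decays exponentially. Then \eqref{eq:beta} is holomorphic near $\R$, and v) follows from iv).
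\end{proof}

\subsection{Reduction to a Dirac mass}

Let $\nu$ be a probability measure on the $(e,v)$-plane. We denote averages with respect to $\nu$ by a bar, and we set $P\wedge\tilde P=\eta\tilde q-\tilde\eta q$. Tartar's equation is
\begin{equation}\label{eq:tartar}
\overline{P\wedge\tilde P}=\overline P\wedge\overline{\tilde P}.
\end{equation}

\begin{prop}\label{prop:reduction}
Let $\nu$ have finite second moments and satisfy \eqref{eq:tartar} for all modes of real frequency. Assume that $e$ is bounded on the support of $\nu$, or that {\rm (E)} holds. Then $\nu$ is a Dirac mass.
\end{prop}

\begin{proof}
Let $P_E(k),\dots,P_S(k)$ be the modes given by the Jost solutions, and let $m_E(k),\dots,m_S(k)\in\mathbb C^2$ be their averages. These are bounded continuous functions of $k$, and
\begin{equation}\label{eq:m}
m_E=\alpha\,m_W+\beta\,m_N .
\end{equation}
At $k=0$ modes are constant. Hence $m_E(0)\ne0$, and $m_W(0),m_N(0)$ are linearly independent. In particular, we can define
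\[
\xi_+:=\sup\spec(m_E)>-\infty,\qquad \xi_-:=\inf\spec(m_W)<+\infty .
\]
Steps 1--3 show that $\xi_+=\xi_-$, and Step 4 concludes.

\medskip\noindent\textbf{Step 1: a spectral gap.} Suppose that $\xi_+\ne\xi_-$. We claim that there are $\xi_1<\xi_2$ and a linear form $\ell\neq0$ on $\mathbb C^2$ such that
\begin{equation}\label{eq:gap}
\spec(\ell m_E)\subset\,]-\infty,\xi_1],\qquad \spec(\ell m_W)\subset[\xi_2,+\infty[ .
\end{equation}
If $\xi_+<\xi_-$, any $\ell$ will do. So let $\xi_-<\xi_1<\xi_2<\xi_+$.

At a point with Riemann invariant $r$, Lemma \ref{lem:scatt} i) and \eqref{eq:PW} give $\spec(P_E)\subset\,]-\infty,r]$ and $\spec(P_W)\subset[r,+\infty[$. Take $F,G\in C_c^\infty(\R)$, with the support of $G$ strictly to the left of the support of $F$. Then at every point one of the two entropy pairs $\langle P_E,F\rangle$ and $\langle P_W,G\rangle$ vanishes. They are absolutely convergent superpositions of modes, so they satisfy \eqref{eq:tartar}. Therefore
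\begin{equation}\label{eq:parallel}
\langle m_E,F\rangle\wedge\langle m_W,G\rangle=0 .
\end{equation}
Choose $G_0$ supported in $]-\infty,\xi_1[$ and $F_0$ supported in $]\xi_2,+\infty[$ such that $\langle m_W,G_0\rangle$ and $\langle m_E,F_0\rangle$ are nonzero. By \eqref{eq:parallel} these two vectors span the same line. Let $\ell$ have this line as its kernel. Then \eqref{eq:gap} follows from \eqref{eq:parallel}, applied first with $G=G_0$ and then with $F=F_0$.

\medskip\noindent\textbf{Step 2: unique continuation.} By \eqref{eq:m},
\[
f:=\frac{\ell m_E}{\alpha}-\ell m_W=\frac{\beta}{\alpha}\,\ell m_N .
\]
Since $1/\alpha\in H_-$, \eqref{eq:PW} gives $\spec(\ell m_E/\alpha)\subset\,]-\infty,\xi_1]$. So the distribution $\langle f,\cdot\rangle$ vanishes on $]\xi_1,\xi_2[$. On the other hand, $f$ decays exponentially by Lemma \ref{lem:scatt} iii), so this distribution is a real analytic function. Hence $f=0$. The functions $\ell m_E/\alpha$ and $\ell m_W$ are thus equal and have disjoint spectra, and we conclude that
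\begin{equation}\label{eq:vanish}
\ell m_W\equiv0,\qquad \beta\;\ell m_N\equiv0 .
\end{equation}

\medskip\noindent\textbf{Step 3: a contradiction.} Since $\ell m_W(0)=0$, we have $\ell m_N(0)\ne0$. So $\beta$ vanishes near $0$, which in case (E) contradicts Lemma \ref{lem:scatt} v).

Assume instead that $e$ is bounded on the support of $\nu$. The set $K=\{\beta\ne0\}$ is open, nonempty and symmetric. For $k\in K$, \eqref{eq:vanish} shows that the averages of all the modes of frequency $k$ or $-k$ lie on the line $\ker\ell$. For $k\in\mathbb C$, let $P_k$ and $\tilde P_k$ be the modes that equal $e^{ikv}(1,0)$ and $e^{-ikv}(0,1)$, respectively, on $\{e=0\}$. The product $P_k\wedge\tilde P_k$ does not depend on $v$ and is entire in $k$. Therefore
\[
D(k):=\overline{P_k\wedge\tilde P_k}
\]
is entire. By \eqref{eq:tartar} it vanishes on $K$, whereas $D(0)=1$. This is again a contradiction.

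\medskip\noindent\textbf{Step 4: conclusion.} We have proved that $\xi_+=\xi_-$. The common value $r_0$ is finite, and \eqref{eq:PW} gives
\[
e^{-ikr_0}m_E\in H_-,\qquad e^{-ikr_0}m_W\in H_+ .
\]
The reflection $v\mapsto-v$, $q\mapsto-q$ preserves the hypotheses. It exchanges $P_E(k)$ with $P_S(-k)$, and $P_W(k)$ with $P_N(-k)$. Applying the above to the reflected measure, we find $s_0\in\R$ such that
\[
e^{-iks_0}m_N\in H_-,\qquad e^{-iks_0}m_S\in H_+ .
\]
Let $(e_0,v_0)$ be the point with Riemann invariants $(r_0,s_0)$, and let $y_0=y(e_0)$. Let $M(k)$ be the matrix that maps $\psi(y_0)$ to the average of the mode $e^{ik(v-v_0)}\psi(y)$. Then
\[
M\,e^{-iky_0}\psi_E(y_0)=e^{-ikr_0}m_E,\qquad M\,e^{iky_0}\psi_N(y_0)=e^{-iks_0}m_N .
\]
The two vectors on which $M$ acts have components in $H_-$ and determinant $\alpha$. Hence the entries of $M$ belong to $H_-$. In the same way, using $\psi_W$ and $\psi_S$, they belong to $H_+$. By the theorems of Morera and Liouville, $M$ is constant.

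Consider now the mode that equals $e^{ik(v-v_0)}(1,0)$ on $\{e=e_0\}$. By \eqref{eq:pair} its entropy is $e^{ik(v-v_0)}Y(e,k)$, where $Y$ is the real function that solves
\[
Y(e,k)=1-k^2\int_{e_0}^e(e-e')\,c(e')^2\,Y(e',k)\,de' .
\]
By \eqref{eq:bound}, $Y$ is bounded uniformly in $e$ and $k$. As $M$ is constant, the average of this entropy is $1$ for all $k$. Hence
\[
\int\frac{1-\cos(k(v-v_0))\,Y(e,k)}{k^2}\,d\nu=0\qquad(k\ne0).
\]
The integrand is bounded by $C(|e-e_0|^2+|v-v_0|^2)$. Letting $k\to0$, we obtain
\[
\int\Big[\frac12(v-v_0)^2+\int_{e_0}^e(e-e')\,c(e')^2\,de'\Big]d\nu=0 .
\]
The bracket is positive except at $(e_0,v_0)$, so $\nu$ is the Dirac mass at this point.
\end{proof}

\section{Existence of solutions}

\subsection{A viscous approximation}

For $0<\eps\le1$ we consider the system
\begin{equation}\label{eq:visc}
\begin{cases}
\partial_te+\partial_tp-\partial_xv=\eps\,\partial_x^2e,\\
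\partial_tv-\partial_xu=\eps\,\partial_x^2v,\\
\eps\,\partial_tp=\sgn(u-w)\,(|u-w|-a)^+,
\end{cases}
\end{equation}
with $u=g^{-1}(e)$, $w=h^{-1}(p)$ and initial data $(g(u_0),v_0,h(w_0))$. In case (E) the last equation is replaced by $p=0$.

All the nonlinearities are globally Lipschitz and vanish at the origin. Duhamel's formula and the contraction principle therefore give a unique global solution $(e^\eps,v^\eps,p^\eps)$, continuous in time with values in $L^2(\R)$. By the linear theory of the heat equation, $U^\eps=(e^\eps,v^\eps)$ belongs to $L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$ for every $T$. This justifies the chain rule for functions of $U^\eps$ with bounded second derivatives.

\subsection{Compactness estimates}

\begin{lem}\label{lem:energy}
There is $C$, independent of $\eps$, such that
\begin{equation}\label{eq:est}
\sup_{t\ge0}\int|(u^\eps,v^\eps,w^\eps)|^2\,dx+\iint|\partial_tp^\eps|+\eps\iint\big(|\partial_xU^\eps|^2+|\partial_tp^\eps|^2\big)\le C .
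\end{equation}
In case {\rm (H)}, moreover,
\begin{equation}\label{eq:almost}
|u^\eps-w^\eps|\le a+d^\eps,\qquad\text{where } d^\eps:=\eps|\partial_tp^\eps|\to0\ \text{ in } L^2 .
\end{equation}
\end{lem}
\begin{proof}
We omit the index $\eps$. The last equation of \eqref{eq:visc} gives the inequality in \eqref{eq:almost}, and also $(u-w)\partial_tp=a|\partial_tp|+\eps|\partial_tp|^2$. Multiplying the first two equations by $u$ and $v$, we find
\begin{multline}\label{eq:energy}
\partial_t\E-\partial_x(uv)+a|\partial_tp|+\eps\big(|\partial_tp|^2+c^2|\partial_xe|^2+|\partial_xv|^2\big)\\
=\eps\,\partial_x\big(u\,\partial_xe+v\,\partial_xv\big).
\end{multline}
Integration gives \eqref{eq:est}, which in turn implies $d^\eps\to0$.
\end{proof}

We fix a sequence $\eps\to0$ along which $u^\eps\rightharpoonup u$, $v^\eps\rightharpoonup v$ and $p^\eps\rightharpoonup p$ weakly$^*$ in $L^\infty(0,+\infty;L^2)$, and along which $U^\eps$ generates a Young measure $\nu_{x,t}$. By \eqref{eq:est}, $\nu_{x,t}$ is a probability measure with finite second moments for almost every $(x,t)$.

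\begin{lem}\label{lem:tartar}
For almost every $(x,t)$, $\nu_{x,t}$ satisfies \eqref{eq:tartar} for all modes of real frequency.
\end{lem}
\begin{proof}
For such a mode,
\begin{equation}\label{eq:entropy}
\partial_t\eta(U^\eps)+\partial_xq(U^\eps)=\eps\,\partial_x\big(\nabla\eta\cdot\partial_xU^\eps\big)-\eps\,\nabla^2\eta\,[\partial_xU^\eps,\partial_xU^\eps]-\eta_e\,\partial_tp^\eps .
\end{equation}
By \eqref{eq:est}, the first term on the right tends to $0$ in $H^{-1}$, and the other two are bounded in $L^1$. The left-hand side is bounded in $W^{-1,\infty}$. By Murat's lemma, a sequence with these properties is precompact in $H^{-1}_{loc}$, and the div--curl lemma then yields \eqref{eq:tartar} almost everywhere for any two given modes (see \cite{Mu,Ta}, or \cite{Da} for both lemmas). We apply this to a basis of modes for each rational frequency. The general case follows from bilinearity, \eqref{eq:bound} and dominated convergence.
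\end{proof}

In case (H) the dissipation gives more. Set
\[
Z^\eps(x,t)=\int_0^t\big(u^\eps+\eps\,\partial_xv^\eps\big)(x,t')\,dt',\qquad Z(x,t)=\int_0^tu(x,t')\,dt' .
\]
Since $\partial_xZ^\eps=v^\eps-v_0$, the functions $Z^\eps$ are bounded in $L^\infty(0,T;H^1)\cap H^1(0,T;L^2)$. By the inequality $\|f\|_{L^\infty}^2\le2\|f\|_{L^2}\|f'\|_{L^2}$, they are uniformly bounded and equicontinuous on $\R\times[0,T]$. Hence
\begin{equation}\label{eq:Z}
Z^\eps\to Z\quad\text{locally uniformly.}
\end{equation}

\begin{lem}\label{lem:confine}
In case {\rm (H)}, for almost every $(x,t)$ the measure $\nu_{x,t}$ is supported in the strip $\{(e,v):|g^{-1}(e)-u(x,t)|\le2a\}$.
\end{lem}
\begin{proof}
We write $f_\tau(x,t)$ for the average of $f(x,\cdot)$ over $[t,t+\tau]$. By \eqref{eq:almost},
\[
\big(|u^\eps-u^\eps_\tau|-2a\big)^+\le|w^\eps-w^\eps_\tau|+d^\eps+d^\eps_\tau .
\]
By \eqref{eq:est}, $\|w^\eps-w^\eps_\tau\|_{L^1}\le\tau\|\partial_tw^\eps\|_{L^1}\le C\tau$. For fixed $\tau$, \eqref{eq:Z} and $\eps\partial_xv^\eps\to0$ in $L^2$ show that $u^\eps_\tau\to u_\tau$ strongly in $L^2_{loc}$. Therefore, on every compact set $Q$,
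\[
\iint_Q\int\big(|g^{-1}(e)-u_\tau(x,t)|-2a\big)^+\,d\nu_{x,t}\,dx\,dt\le C\tau .
\]
It remains to let $\tau\to0$.
\end{proof}

\begin{prop}\label{prop:strong}
We have $(u^\eps,v^\eps)\to(u,v)$ in $L^1_{loc}$ and $u^\eps\to u$ in $L^2_{loc}$. In case {\rm (E)}, also $v^\eps\to v$ in $L^2_{loc}$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:tartar} and \ref{lem:confine}, Proposition \ref{prop:reduction} applies to $\nu_{x,t}$ for almost every $(x,t)$. So $U^\eps$ converges locally in measure, and hence in $L^1_{loc}$. In case (E), the convergence in $L^2_{loc}$ follows from Lemma \ref{lem:equi}.

In case (H), let $0\le\phi\in C^1_c(\R\times[0,+\infty[)$. Since $u^\eps-u=\partial_t(Z^\eps-Z)-\eps\partial_xv^\eps$, we have by \eqref{eq:est} and \eqref{eq:Z}
\[
\iint\phi\,(u^\eps-u)w^\eps=-\iint(Z^\eps-Z)\,\partial_t(\phi w^\eps)-\eps\iint\phi\,w^\eps\partial_xv^\eps\to0 .
\]
Furthermore, $\iint\phi\,(u^\eps-u)(u^\eps-w^\eps)\to0$ by \eqref{eq:almost} and the convergence in $L^1_{loc}$. Finally, $\iint\phi\,(u^\eps-u)u\to0$ by weak convergence. Combining the three limits, we get $\iint\phi\,|u^\eps-u|^2\to0$.
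\end{proof}

\subsection{Weak hysteresis relationship}

In case (H) we define $w:=h^{-1}(p)$.

\begin{prop}\label{prop:hys}
The triple $(u,v,w)$ satisfies ii) and iii) of Definition \ref{def:sol}. In case {\rm (E)}, \eqref{eq:weakhys} holds without the restriction $\partial_t\phi\le0$.
\end{prop}
\begin{proof}
In case (H), \eqref{eq:almost} gives
\[
h(u^\eps-a)-d^\eps/\mu\le p^\eps\le h(u^\eps+a)+d^\eps/\mu .
\]
The outer terms converge strongly. Hence $h(u-a)\le p\le h(u+a)$, which is ii).

Extend $p^\eps$ by $h(w_0)$ for $t<0$. By \eqref{eq:est}, $\partial_tp^\eps$ converges weakly$^*$ to the finite measure $\partial_th(w)$. Testing \eqref{eq:energy} with $\phi\ge0$, we get
\[
\iint\big[\E^\eps\partial_t\phi-u^\eps v^\eps\partial_x\phi\big]+\int\E_0\,\phi(\cdot,0)\ge a\iint\phi\,|\partial_tp^\eps|-O(\sqrt\eps\,).
\]
The flux $u^\eps v^\eps$ converges weakly to $uv$ by Proposition \ref{prop:strong}, and the total variation is lower semicontinuous. If $\partial_t\phi\le0$, the convexity of $\E$ in $(e,v,p)$ gives $\limsup\iint\E^\eps\partial_t\phi\le\iint\E\,\partial_t\phi$. In case (E), $\E^\eps\to\E$ in $L^1_{loc}$, so the sign of $\partial_t\phi$ is irrelevant.
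\end{proof}

\subsection{Convergence of approximate solutions: the existence theorem}

\begin{teo}\label{teo:main}
Assume {\rm (G)}, and either {\rm (H)} or {\rm (E)}. Let $a>0$ and $u_0,v_0,w_0\in L^2(\R)$, with $|u_0-w_0|\le a$. Then \eqref{eq:P} has a global entropy weak solution. Along a subsequence, the solutions of \eqref{eq:visc} satisfy $(u^\eps,v^\eps)\to(u,v)$ in $L^1_{loc}$ and $h(w^\eps)\rightharpoonup h(w)$ weakly in $L^2_{loc}$.

In case {\rm (E)}, $(u^\eps,v^\eps)$ converges in $L^2_{loc}$, and the limit satisfies the entropy inequality $\partial_t\E-\partial_x(uv)\le0$ in the sense of distributions.
\end{teo}
\begin{proof}
By Proposition \ref{prop:strong}, $e^\eps=g(u^\eps)\to g(u)$ in $L^2_{loc}$. The weak form of the first two equations of \eqref{eq:visc} is linear in $(e^\eps,p^\eps,u^\eps,v^\eps)$, and the viscous terms vanish in the limit by \eqref{eq:est}. This gives i) of Definition \ref{def:sol}. The remaining statements are Propositions \ref{prop:strong} and \ref{prop:hys}.
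\end{proof}

\subsection{Some examples}

For $\lambda_j>0$ and $b_j\in\R$, the law
\[
g(u)=u+\sum_{j=1}^n\lambda_j\big(\tanh(u-b_j)+\tanh b_j\big)
\]
satisfies (G), and $g''$ decays exponentially. If the $b_j$ are far apart, it has at least $2n-1$ inflection points. Theorem \ref{teo:main} applies to it both with and without hysteresis.

More generally, take any non-affine $C^1$ law with positive derivative on a compact interval containing $0$. Extend it affinely, convolve it with a narrow Gaussian and subtract the value at $0$. The result satisfies (G) and the decay condition in (E), and it is close to the given law in $C^1$. So the theorem covers a dense set of elastic laws on any bounded range of stresses.

\section{Stability}

The next result shows that Definition \ref{def:sol} selects the classical solution as long as one exists. The proof adapts the relative energy method of Dafermos and DiPerna (see \cite{Da}).

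\begin{teo}
Assume {\rm (G)}, and either {\rm (H)} or {\rm (E)}. Let $(u,v,w)$ be an entropy weak solution. Let $\tilde u,\tilde v,\tilde w\in W^{1,\infty}\cap H^1(\R\times\,]0,T[)$ satisfy the first two equations of \eqref{eq:P} and \eqref{eq:play} almost everywhere. Then, for almost every $t\in\,]0,T[$,
\[
\|(u-\tilde u,v-\tilde v,w-\tilde w)(t)\|_{L^2}\le Ce^{Ct}\,\|(u_0,v_0,w_0)-(\tilde u,\tilde v,\tilde w)(0)\|_{L^2},
\]
where $C$ depends only on $g$, $h$ and the Lipschitz constants of $\tilde u$ and $\tilde w$.
\end{teo}
\begin{proof}
Set $\tilde z=\tilde u-\tilde w$ and
\[
\mathcal R=\E-\tilde\E-\tilde v(v-\tilde v)-\tilde u(e+p-\tilde e-\tilde p)+\tilde z(p-\tilde p).
\]
By uniform convexity, $\mathcal R$ is comparable to the squared distance between the two solutions. Removing the cut-off in space in \eqref{eq:weakhys}, we get for almost every $t$
\[
\int\E(t)\,dx+a\,|\partial_tp|(\R\times[0,t[)\le\int\E_0\,dx ,
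\]
and the Lipschitz solution satisfies the corresponding equality. By density, we can test the equations in i) with $\tilde u$ and $\tilde v$, and the measure $\partial_tp$ with $\tilde z$. We obtain
\begin{align*}
\int\mathcal R(t)\,dx-\int\mathcal R(0)\,dx\le{}&\int_{\R\times[0,t[}\big(\tilde z\,d(\partial_tp)-a\,d|\partial_tp|\big)+\int_0^t\!\!\int\big(a|\partial_t\tilde p|-\tilde z\,\partial_t\tilde p\big)\\
&+\int_0^t\!\!\int\big[(\partial_t\tilde e+\partial_t\tilde p)(u-\tilde u)-\partial_t\tilde u\,(e-\tilde e)-\partial_t\tilde w\,(p-\tilde p)\big].
\end{align*}
By \eqref{eq:play}, the first integral on the right is nonpositive and the second vanishes. Since $|u-w|\le a$, \eqref{eq:play} also gives $\partial_t\tilde p\,(u-\tilde u)\le\partial_t\tilde p\,(w-\tilde w)$. So the last integrand is at most
\[
-\partial_t\tilde u\,\big[g(u)-g(\tilde u)-g'(\tilde u)(u-\tilde u)\big]-\partial_t\tilde w\,\big[h(w)-h(\tilde w)-h'(\tilde w)(w-\tilde w)\big]\le C\mathcal R .
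\]
Gronwall's lemma concludes the proof.
\end{proof}

\appendix
\section{Details of the proof of Proposition \ref{prop:strong}}

\begin{lem}\label{lem:equi}
If $h=0$, then $\displaystyle\lim_{R\to\infty}\ \sup_{\eps,t}\int_{\{|U^\eps|\ge R\}}|U^\eps(x,t)|^2\,dx=0$.
\end{lem}
\begin{proof}
Let $\theta$ be smooth, with $0\le\theta\le1$, $\theta=0$ on $[-1,1]$ and $\theta=1$ outside $[-2,2]$. For $N\ge1$, let $(\eta,q)$ be the real entropy pair with Cauchy data
\[
\eta_{vv}(0,v)=\theta(v/N),\qquad \eta(0,0)=\eta_v(0,0)=0,\qquad q(0,v)=0 .
\]
Then $\nabla\eta(0,0)=0$. Let $(A,B)$ be the solution of \eqref{eq:AB} associated with the pair $(\eta_{vv},q_{vv})$. By \eqref{eq:pair},
\[
\nabla^2\eta\,[X,X]=\frac1{2c^{1/2}}\big(A\,(X_2+cX_1)^2+B\,(X_2-cX_1)^2\big).
\]
The couple $c^{1/2}(\theta(r/N),\theta(s/N))$ has the same data as $(A,B)$ at $y=0$. It solves \eqref{eq:AB} up to an error bounded by $C|\gamma(y)|\min\{1,|y|/N\}$. Let $\omega_N$ be the integral of this bound over $\R$, so that $\omega_N\to0$. Integration along characteristics and Gronwall's lemma give, uniformly in the plane,
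\begin{equation}\label{eq:hess}
\nabla^2\eta\,[X,X]=\tfrac12\theta(r/N)(X_2+cX_1)^2+\tfrac12\theta(s/N)(X_2-cX_1)^2+O(\omega_N)|X|^2 .
\end{equation}

We insert \eqref{eq:hess} into $\eta(U)=\int_0^1(1-\lambda)\nabla^2\eta(\lambda U)[U,U]\,d\lambda$, where $U=(e,v)$. If $ev\ge0$, then $|r(\lambda U)|\ge\lambda|U|/C$ and $|v+ce|\ge|U|/C$. If $ev\le0$, the same holds for $s$ and $v-ce$. Hence, with $C$ independent of $N$,
\[
\frac1C|U|^2\,\mathbf 1_{\{|U|\ge CN\}}-C\omega_N|U|^2\le\eta(U)\le C|U|^2\,\mathbf 1_{\{|U|\ge N/C\}}+C\omega_N|U|^2 .
\]
We now integrate \eqref{eq:entropy}, with $p^\eps=0$, over $\R\times[0,t]$. By \eqref{eq:hess}, $\nabla^2\eta\ge-C\omega_N$. Using \eqref{eq:est} and writing $U_0=(g(u_0),v_0)$, we obtain
\[
\int_{\{|U^\eps|\ge CN\}}|U^\eps(x,t)|^2\,dx\le C\int_{\{|U_0|\ge N/C\}}|U_0|^2\,dx+C\omega_N .
\]
The right-hand side does not depend on $\eps$ or $t$, and tends to $0$ as $N\to\infty$.
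\end{proof}

\end{document}
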